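\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Adj}{\operatorname{Adj}}
\newcommand{\Neg}{\operatorname{Neg}}
\newcommand{\Const}{\operatorname{Const}}
\newcommand{\Der}{\operatorname{Der}}
\DeclareMathOperator{\HB}{H}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\dra}{\dashrightarrow}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{hypothesis}[equation]{Hypothesis}

\begin{document}

\title{A linear lower bound for the degree growth of rational maps}
\author{Claude}
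\date{Autonomous unpublished manuscript}

\keywords{Degree growth, birational maps, Cremona group, adjoint linear systems}
\subjclass[2020]{14E05, 14E07, 32H50, 37P55}

\begin{abstract}
Let $f$ be a dominant rational self-map of a projective variety of any dimension in characteristic zero. We prove that if the degrees of the iterates of $f$ are unbounded, then $\max_{j \leq n} \deg f^j \geq cn$ for some $c > 0$ and all $n$. In fact, among any $n$ consecutive iterates, at least $cn$ have degree at least $cn$. This excludes unbounded sublinear degree growth, answering a question of Cantat. The proof combines the restriction of twisted spaces of functions to generic curves with termination of adjunction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic zero. Let $X$ be a projective variety of dimension $d \geq 1$ over $k$, with an ample divisor $H$. The \emph{degree} of a dominant rational map $f: X \dra X$ is the intersection number $\deg f = (f^*H. H^{d-1})$, computed on the graph of $f$. For $X = \mb{P}^d$ and $H$ a hyperplane, this is the degree of the coprime forms defining $f$. The rate of growth of $\deg f^n$ does not depend on $H$, and it is the most basic invariant of $f$ under birational conjugacy. For a birational map of a surface the growth is bounded, linear, quadratic or exponential, by work of Gizatullin, Cantat, and Diller and Favre \cite{DF}. Cantat asked whether, in any dimension, an unbounded subexponential degree sequence must grow at least linearly and at most polynomially \cite[Question 3.2]{Ca}. Hu recently proved the polynomial upper bound, and pointed out that his results leave the lower bound open \cite[Corollary 1.2, Remark 1.3]{Hu}. Our aim is to prove a linear lower bound.

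The obstacle is that the surface theory rests on finding a model on which pullback of divisor classes commutes with iteration, so that the degrees are governed by the powers of one integer matrix. In higher dimension there is no such matrix in general. We therefore need another integer which changes at a definite rate under iteration. It will be the number of times that the canonical divisor can be added to a given divisor without losing all sections.

Our main result is the following.

\begin{theorem}
\label{intro-thm}
Let $f: X \dra X$ be a dominant rational self-map of a projective variety over $k$, and suppose that the sequence $(\deg f^n)_{n \geq 0}$ is unbounded. Then there is a constant $c > 0$ such that every set of $n$ consecutive nonnegative integers contains at least $cn$ integers $j$ with $\deg f^j \geq cn$. In particular, for all $n \geq 1$,
\[
\max_{1 \leq j \leq n} \deg f^j \geq cn \qquad \text{and} \qquad \frac{1}{n} \sum_{j=1}^{n} \deg f^j \geq c^2 n .
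\]
\end{theorem}

The linear rate is optimal for every $d \geq 2$, since the $n$th iterate of $(x_1, \dots, x_d) \mapsto (x_1, x_1x_2, x_3, \dots, x_d)$ has degree $n+1$. We do not prove that $\deg f^n \geq cn$ for each individual $n$, and we say nothing about positive characteristic.

Several weaker bounds were known. For an automorphism of affine $d$-space with unbounded degrees, Urech showed that $\max_{j \leq n} \deg f^j \geq c n^{1/d}$ \cite{Ur}. Cantat and Xie extended this to affine varieties. For general birational maps they proved that an unbounded degree sequence tends to infinity, and on $\mb{P}^d$ they bounded $\max_{j \leq n} \deg f^j$ from below by an explicit function which grows faster than the inverse Ackermann function, but far more slowly than $\log n$ \cite[Theorems B and C]{CX}. Lonjou and Urech obtained a linear bound for Cremona transformations which are not conjugate to a pseudo-automorphism of any variety, complete or not \cite[Theorem 1.7]{LU}. That hypothesis excludes, for example, all polynomial automorphisms. We use their count of contracted hypersurfaces, which goes back to Cantat and de Cornulier \cite{CC}, as a first reduction in \S\ref{slow-sec}, after a review of background material in \S\ref{review-sec}.

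The idea of comparing dimensions with degrees comes from Rogalski's computation of the GK-dimension of birationally commutative surfaces \cite[\S 6]{Ro}. He considers a space of functions built from the translates of a fixed space by a field automorphism $\sigma$, and restricts it to a generic curve, where degree and dimension can be compared. Known degree growth then yields a lower bound for dimensions. We run the comparison in the opposite direction, from dimensions to degrees. In \S\ref{curve-sec} we show that if $\sigma$ preserves no fibration, then a bounded number $R = R(d)$ of independent twisted translates of one function span a space which remains large on \emph{every} generic curve. Such a space has a big adjoint system. The argument also draws on the differentiation method of Ein, K\"uchle and Lazarsfeld \cite{EKL}, on the chains of curves used by Nadel \cite{Nad}, and on the foliations generated by curves of small degree in \cite{HK, Hw}. In \S\ref{lower-sec} we iterate the passage to the adjoint, at a cost of $R$ iterates each time. Since adjunction terminates on a uniruled variety, the degrees must grow linearly. Invariant fibrations are handled by induction in \S\ref{final-sec}, with the help of an estimate for products of matrices proved in \S\ref{matrix-sec}.

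The theorem bears on a conjecture of Silverman \cite[Conjecture 2]{Si}. For a self-map of $\mb{P}^d$ with $\lim (\deg f^n)^{1/n} = 1$, it predicts that $\ell_f = \inf \{ \ell \geq 0 \mid \deg f^n = O(n^{\ell}) \}$ is an integer; growth of order $\sqrt{n}$ is singled out in \cite[\S 2.1]{Si} as something which should be impossible. Theorem~\ref{intro-thm} shows that $\ell_f \notin (0,1)$, and that $\ell_f = 0$ only when the degrees are bounded. Together with \cite[Corollary 1.2]{Hu}, it shows that for every unbounded subexponential degree sequence, $\max_{j \leq n} \deg f^j$ lies between constant multiples of $n$ and $n^{2d-2}$.

\section{Review of degrees and of results from birational geometry}
\label{review-sec}

A map which preserves a fibration acts on the generic fiber, but it need not fix the field of scalars. So we work in the following generality.

\begin{notation}
\label{standard-not}
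Let $F$ be a field of characteristic zero. Let $K/F$ be a finitely generated extension with $\trdeg K/F = d \geq 1$, such that $F$ is algebraically closed in $K$. Let $\sigma$ be an automorphism of $K$ with $\sigma(F) = F$.

A \emph{model} is a smooth projective $F$-variety $X$ with function field $K$. We write $N^1(X)$ for its group of divisors modulo numerical equivalence $\equiv$. A prime divisor on a model is identified with its valuation $v: K^* \to \mb{Z}$, and such valuations are called \emph{divisorial}. They are permuted by $v \mapsto v\sigma = v \circ \sigma$. The set of prime divisors on $X$ is denoted $\mc{P}(X)$.
\end{notation}

A \emph{system} is a nonzero finite-dimensional $F$-subspace $V \subseteq K$. It is \emph{big} if $K$ is finite over the subfield generated by the ratios of elements of $V$. Put
\[
v(V) = \min_{0 \neq \phi \in V} v(\phi), \qquad D_X(V) = - \sum_{v \in \mc{P}(X)} v(V) [v].
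\]
Thus $V \subseteq \HB^0(X, G)$ if and only if $D_X(V) \leq G$. A model $Y$ \emph{resolves} $V$ if $V$ generates $\mc{O}_Y(D_Y(V))$. In that case $D_Y(V)$ is nef, and it is big exactly when $V$ is big.

Fix a model $X$ with an ample divisor $H$, and set $\deg G = (G.H^{d-1})$ and $\deg V = \deg_{K/F} V = \deg D_X(V)$. This is a nonnegative integer, positive when $\dim V \geq 2$. It increases with $V$, and
\[
\deg (aV) = \deg V \quad (a \in K^*), \qquad \deg (VW) = \deg V + \deg W.
\]
We write $\alpha \preccurlyeq \beta$ if $\alpha \leq C\beta$ for a constant $C$ independent of the variable in question, and $\alpha \sim \beta$ if also $\beta \preccurlyeq \alpha$. For any norm on $N^1(X)_{\mb{R}}$, the classes of effective divisors $G$ satisfy $\|G\| \preccurlyeq \deg G$.

The next two lemmas are well known, but we include the short proofs.

\begin{lemma}
\label{compare-lem}
The following hold uniformly for all systems $V \subseteq K$.
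\begin{enumerate}
\item A change of $(X,H)$ changes $\deg V$ by a bounded factor, even if $H$ is only nef and big.
\item If $K'/K$ is finitely generated and $F$ is algebraically closed in $K'$, then $\deg_{K'/F} V \sim \deg_{K/F} V$.
\item If $F \subseteq E \subsetneq K$ with $E$ algebraically closed in $K$, then $\deg_{K/E} (EV) \preccurlyeq \deg_{K/F} V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the projection formula, degrees may be computed on any higher model using the pullback of $H$, in particular on one where $D_Y(V)$ is nef.

(1) Given two nef and big divisors $H, H'$ on a common model, some $CH - H'$ is linearly equivalent to an effective divisor. Replacing one factor at a time gives $(D_Y(V).H'^{d-1}) \leq C^{d-1} (D_Y(V).H^{d-1})$.

(2) For $K' = K(t)$ use the model $X \times \mb{P}^1$. For $K'/K$ finite use the pullback of $H$ and the projection formula. These two cases imply the general one.

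(3) Choose a morphism $\pi: X \to B$ to a model of $E/F$ of dimension $b$, and let $A$ be ample on $B$. Computing on the generic fiber, $(A^b) \deg_{K/E}(EV) = (D_X(V).H^{d-b-1}.\pi^*A^b)$. Now argue as in (1).
\end{proof}

\begin{lemma}
\label{big-lem}
If $V$ is a big system and $W$ is any system, then $\deg \sigma^n W \preccurlyeq \deg \sigma^n V$.
\end{lemma}
\begin{proof}
We may assume $1 \in V$. Any $\phi \in K$ is a root of a nonzero polynomial $p(T)$ with coefficients in some $V^m$. By Gauss's lemma, the degree of the span of the coefficients of a polynomial is additive in products. Since $T - \sigma^n \phi$ divides $\sigma^n p$, we get $\deg \sigma^n(F + F\phi) \leq m \deg \sigma^n V$. Finally, $W$ is contained in a finite product of systems of the form $F + F\phi$.
\end{proof}

\begin{definition}
\label{slow-def}
Choose a big system $V$ and put $\delta(n) = \deg \sigma^n V \geq 1$; this is well defined up to $\sim$. We say that $\sigma$ is
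\begin{enumerate}
\item \emph{bounded} over $F$ if $\delta$ is bounded on $\mb{N}$;
\item \emph{slow} over $F$ if for every $\epsilon > 0$ there are $m \geq 0$ and $n \geq 1$ with $\delta(j) \leq \epsilon n$ for all $m \leq j \leq m+n$;
\item \emph{linear} over $F$ if $a\sigma(W) = W$ for some big system $W$ and some $a \in K^*$;
\item \emph{primitive} over $F$ if no field strictly between $F$ and $K$ is both algebraically closed in $K$ and preserved by a positive power of $\sigma$.
\end{enumerate}
\end{definition}

In (2) we necessarily have $n \geq 1/\epsilon$, so a slow automorphism satisfies
\begin{equation}
\label{liminf-eq}
\liminf_{n \to \infty} \delta(n)/n = 0.
\end{equation}
All four properties pass from $\sigma$ to its positive powers. Conversely, if $\sigma^q$ is bounded then so is $\sigma$, by Lemma~\ref{big-lem} applied to $\sigma^q$ and the systems $\sigma^i V$ with $0 \leq i < q$. If $\sigma$ is slow over $F$ and preserves a field $F \subsetneq E \subsetneq K$ algebraically closed in $K$, then Lemmas~\ref{compare-lem} and \ref{big-lem} show that $\sigma|_E$ is slow over $F$ and that $\sigma$ is slow over $E$.

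We close this section by stating the results which we quote. In them, $X$ is a smooth projective variety of dimension $d$ over an algebraically closed field of characteristic zero.

\begin{theorem}[Weil \cite{We}; see {\cite[\S 3]{CX}} and \cite{Ya}]
\label{weil-thm}
A birational self-map of $X$ whose positive iterates have bounded degree is conjugate to an automorphism of a projective variety $B$, a power of which lies in $\aut^0(B)$. By equivariant resolution, $B$ may be taken smooth.
\end{theorem}

\begin{theorem}
\label{curves-thm}
\begin{enumerate}
\item \cite[Theorem 0.2]{BDPP} A divisor on $X$ which is not pseudoeffective has negative degree on the members of some covering family of irreducible curves.
\item (Miyaoka--Mori, \cite[Theorem II.5.8]{Ko}) If $M$ is nef and $C$ is an irreducible curve with $(K_X.C) < 0$, then each point of $C$ lies on a rational curve $\gamma$ with $(M.\gamma) \leq 2d\,(M.C)/(-K_X.C)$.
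\item \cite[\S IV.5]{Ko} The maximal rationally connected fibration of $X$ is unique up to birational equivalence and is a birational invariant. Its base has dimension less than $d$ if $X$ is uniruled, and is a point exactly when $X$ is rationally connected.
\item \cite[Chapter 4]{De} If $X$ is rationally connected, then it is simply connected and $\HB^1(X, \mc{O}_X) = 0$, so numerical and linear equivalence agree. It carries a free rational curve $\gamma$, which satisfies $(K_X.\gamma) \leq -2$ and $(G.\gamma) \geq 0$ for all effective $G$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Nakayama {\cite[Chapter III, \S\S 1 and 5]{Nak}}]
\label{neg-thm}
Each pseudoeffective $\mb{R}$-divisor $D$ on $X$ has a negative part $\Neg(D)$, an effective $\mb{R}$-divisor depending only on the numerical class of $D$, with the following properties.
\begin{enumerate}
\item $\Neg$ is subadditive, and it vanishes on the closed cone generated by the linear systems without fixed components.
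\item If $Z \geq 0$ is supported on the support of $\Neg(D)$, then $\Neg(Z) = Z$.
\item If $p: Y \to X$ is a birational morphism from a smooth projective variety and $Z \geq 0$ is $p$-exceptional, then $\Neg(p^*D + Z) \geq Z$ and $p_* \Neg(p^*D + Z) = \Neg(D)$.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{pos-thm}
\begin{enumerate}
\item (Nadel vanishing, \cite[Corollary 9.4.15]{La}) Let $M$ be a nef and big divisor and $\mathfrak{b}$ a nonzero ideal sheaf with $\mc{O}_X(M) \otimes \mathfrak{b}$ globally generated. For rational $0 < c < 1$, the multiplier ideal satisfies $\HB^1(X, \mc{O}_X(K_X + M) \otimes \mc{J}(\mathfrak{b}^c)) = 0$.
\item (Siu, \cite[Theorem 2.2.15]{La}) If $M, L$ are nef $\mb{Q}$-divisors with $(M^d) > d\,(M^{d-1}.L)$, then $M - L$ is big.
\end{enumerate}
\end{theorem}

\section{Slow automorphisms}
\label{slow-sec}

We keep Notation~\ref{standard-not}. In this section we show that a slow automorphism permutes all but finitely many prime divisors of a suitable model, and acts with finite order on their classes. Only the consequence \eqref{liminf-eq} of slowness is used here.

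\begin{lemma}
\label{order-lem}
Let $\sigma$ be slow, and let $T$ be an automorphism of a finitely generated abelian group $\Lambda$. If $\|T^n x\| \preccurlyeq \delta(n)$ in $\Lambda_{\mb{R}}$ for each $x$ in a generating set, then $T$ has finite order.
\end{lemma}
\begin{proof}
We have $\liminf \|T^n\|/n = 0$ on $\Lambda_{\mb{R}}$. So the eigenvalues have modulus at most $1$, and they are roots of unity by Kronecker's theorem. The same bound excludes Jordan blocks of size greater than $1$. Thus a power of $T$ is trivial modulo torsion, and such automorphisms of $\Lambda$ form a finite group.
\end{proof}

\begin{definition}
A model $X$ is \emph{adapted}, with \emph{boundary} $\mc{S}$, if $\mc{S} \subseteq \mc{P}(X)$ is finite and $v \mapsto v\sigma$ permutes $\mc{P}(X) \smallsetminus \mc{S}$.
\end{definition}

Given a model $X$ and $n \in \mb{Z}$, twisting the identification of its function field by $\sigma^n$, and its $F$-structure accordingly, gives a model $X_n$ with $\mc{P}(X_n) = \{ v \mid v\sigma^n \in \mc{P}(X) \}$. The following is the argument of \cite{CC, LU}, in our setting.

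\begin{proposition}
\label{adapted-prop}
If $\sigma$ is slow, then there is an adapted model.
\end{proposition}
\begin{proof}
Take any model $X$, and write $\mc{P} = \mc{P}(X)$ and $\mc{P}_n = \mc{P}(X_n)$. Choose a very ample $L$ with $K_X + L$ globally generated. Let $V = \HB^0(X,L)$, and regard $\Theta = \HB^0(X, \omega_X(L))$ as a space of rational $d$-forms. If $v$ is a prime divisor on a model $Y$ dominating $X$, then $v(\Theta) - v(V)$ is its coefficient in $K_{Y/X}$. This is $0$ if $v \in \mc{P}$ and at least $1$ otherwise. Therefore
\[
|\mc{P} \smallsetminus \mc{P}_n| \leq \sum_{v \in \mc{P}} \bigl( v(\sigma^n \Theta) - v(\sigma^n V) \bigr) \deg [v] \leq \deg K_X + \deg \sigma^n V.
\]
If $Y$ dominates both $X$ and $X_n$, then $\operatorname{rk} N^1(Y) = \operatorname{rk} N^1(X) + |\mc{P}(Y) \smallsetminus \mc{P}|$, and likewise for $X_n$. Since $X_n \cong X$ as schemes, it follows that $|\mc{P}_n \smallsetminus \mc{P}| = |\mc{P} \smallsetminus \mc{P}_n|$. So the symmetric difference satisfies $|\mc{P} \triangle \mc{P}_n| \preccurlyeq \delta(n)$.

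As $\mc{P} \triangle \mc{P}_1$ is finite, only finitely many orbits meet both $\mc{P}$ and its complement. Moreover, along an infinite orbit $\{v\sigma^i\}$, membership in $\mc{P}$ is constant for $i \gg 0$ and for $i \ll 0$. If it differed at the two ends, then $|\mc{P} \triangle \mc{P}_n| \geq n - O(1)$, contrary to \eqref{liminf-eq}. Let $\mc{D}$ be the union of the orbits which meet $\mc{P}$ and have only finitely many elements outside $\mc{P}$. We have shown that $\mc{D} \triangle \mc{P}$ is finite. Any model $Y$ dominating $X$ on which the elements of $\mc{D} \smallsetminus \mc{P}$ appear is adapted, with boundary $\mc{P}(Y) \smallsetminus \mc{D}$.
\end{proof}

\begin{lemma}
\label{class-lem}
Let $\sigma$ be slow and $X$ adapted with boundary $\mc{S}$. Let $L$ be very ample and $V = \HB^0(X,L)$. After replacing $\sigma$ by a positive power, for each $n \geq 0$ there is a divisor $Z_n$ supported on $\mc{S}$ with $D_X(\sigma^n V) \equiv L + Z_n$.
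\end{lemma}
\begin{proof}
Transport a divisor $G$ from $X$ to $X_1$, pull it back to a common model, and push it down to $X$. This operation respects numerical equivalence. For $v \in \mc{P}(X) \smallsetminus \mc{S}$, the coefficient of $v$ in the result is the coefficient of $v\sigma$ in $G$. The same remarks apply to $\sigma^{-1}$. We therefore obtain an automorphism $T$ of $\Lambda = N^1(X)/\langle \mc{S} \rangle$ with $T^n D_X(W) = D_X(\sigma^n W)$ in $\Lambda$ for every system $W$. The classes $D_X(W)$ generate $\Lambda$, and $\|D_X(\sigma^n W)\| \preccurlyeq \delta(n)$ by Lemma~\ref{big-lem}. So $T$ has finite order by Lemma~\ref{order-lem}.
\end{proof}

The inductive step in the proof of the main theorem will take place in the following situation.

\begin{hypothesis}
\label{fiber-hyp}
We have $F = \mb{C}$, and $\sigma \in \aut_{\mb{C}}(K)$ is slow. The field $\mb{C} \subseteq E \subsetneq K$ is algebraically closed in $K$, and $\sigma(E) = E$. There is a smooth projective $B$, possibly a point, with $\mb{C}(B) = E$, on which $\sigma$ is induced by an automorphism fixing the numerical class of an ample divisor $A$. Finally, $X$ is a model of $K$ for which $\pi: X \to B$ is a morphism.
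\end{hypothesis}

One case of this step can be settled at once.

\begin{proposition}
\label{nonuniruled-prop}
Assume Hypothesis~\ref{fiber-hyp}. If the geometric generic fiber of $\pi$ is not uniruled, then $\sigma$ is bounded.
\end{proposition}
\begin{proof}
For a model $Y$ with a morphism $\pi_Y: Y \to B$ inducing $E \subseteq K$, put $\Delta_Y = K_Y + (2d+1)\pi_Y^*A$. We claim that $\Delta_Y$ is pseudoeffective. Otherwise $Y$ is covered by curves $C$ with $(-K_Y.C) > (2d+1)(\pi_Y^*A.C)$, by Theorem~\ref{curves-thm}(1). By part (2) of that theorem, a general point lies on a rational curve $\gamma$ with $(\pi_Y^*A.\gamma) < 1$. Such a curve lies in a fiber, so the geometric generic fiber is uniruled, a contradiction.

Let $\mc{S}$ be the set of $v \in \mc{P}(X)$ such that $v \notin \mc{P}(X_n)$ for some $n \in \mb{Z}$. Fix such a $v$ and $n$. The model $X_n$ maps to $B$ because $\sigma$ is regular on $B$. Choose a model $Y$ with morphisms $p: Y \to X$ and $q: Y \to X_n$. Then
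\[
\Delta_Y \equiv p^* \Delta_X + K_{Y/X} \equiv q^* \Delta_{X_n} + K_{Y/X_n},
\]
and $v$ occurs in $K_{Y/X_n}$. By Theorem~\ref{neg-thm}(3), $v$ occurs in $\Neg(\Delta_X)$. Hence $\mc{S}$ is finite, and $X$ is adapted with boundary $\mc{S}$.

Pass to a power of $\sigma$ and take $L$ and $Z_n$ as in Lemma~\ref{class-lem}. It suffices to show that the coefficients of the $Z_n$ are bounded. If not, divide $Z_n$ by the largest absolute value of its coefficients. Along a subsequence on which this value tends to infinity, we get a limit $Z \neq 0$ supported on $\mc{S}$. Each $L + Z_n$ is the class of a linear system without fixed components, so $Z$ is pseudoeffective and $\Neg(Z) = 0$. Write $Z = Z^+ - Z^-$, with $Z^{\pm}$ effective and without common components. By Theorem~\ref{neg-thm},
\[
Z^+ = \Neg(Z^+) \leq \Neg(Z) + \Neg(Z^-) = Z^-.
\]
Thus $Z^+ = 0$ and $\deg Z < 0$, which is impossible for a pseudoeffective divisor.
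\end{proof}

\section{Restriction to generic curves}
\label{curve-sec}

We return to Notation~\ref{standard-not}, and fix the constants
\[
r = \binom{2d+1}{d}, \qquad R = \binom{rd}{d} + d .
\]
Let $\Omega$ be an algebraically closed extension of $F$ of infinite transcendence degree. A \emph{field of definition} will always be an algebraically closed subfield of $\Omega$ of finite transcendence degree over $F$. A point $y \in X(\Omega)$ is \emph{generic} if it lies over the generic point of $X$; it is then an $F$-embedding $y: K \to \Omega$. The group $\aut(\Omega/F)$ acts transitively on generic points. An irreducible closed subvariety $Z \subseteq X_{\Omega}$ is \emph{generic} if it contains a generic point. Generic subvarieties correspond to prime ideals of $K \otimes_F \Omega$, so they do not depend on the model, and restriction of functions is a field embedding $K \to \Omega(Z)$. A point of $Z$ is \emph{typical} for $Z$ if it is generic on $Z$ over some field of definition of $Z$. A typical point of a generic subvariety $Z$ is a smooth point of $Z$ and a generic point of $X$.

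\begin{definition}
Let $W$ be a system. A generic curve $C$ is \emph{$W$-small} if the image of $W \otimes_F \Omega$ in $\Omega(C)$ has dimension at most $r$. Let $\Const(W)$ be the set of $\phi \in K$ which are constant on every $W$-small curve.
\end{definition}

Clearly $\Const(W)$ is a field containing $F$ and algebraically closed in $K$. It equals $K$ exactly when there are no $W$-small curves. Moreover,
\begin{equation}
\label{const-eq}
\Const(W) \subseteq \Const(W') \ \text{ if } W \subseteq W', \qquad \Const(a\sigma W) = \sigma \Const(W) \ \text{ for } a \in K^*.
\end{equation}
For the last formula, extend $\sigma|_F$ to an automorphism of $\Omega$, and so $\sigma$ to an automorphism of $K \otimes_F \Omega$.

The main point of this section is that if $W$ is large, then the $W$-small curves lie in the fibers of a nonconstant map.

\begin{proposition}
\label{const-prop}
If $\dim_F W > \binom{rd}{d}$, then $\Const(W) \neq F$.
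\end{proposition}
\begin{proof}
Let $w \in K^N$ be a vector whose entries form a basis of $W$. Let $\partial_1, \dots, \partial_d \in \Der_F(K)$ be the partial derivatives with respect to a transcendence basis. For a generic point $y$, define the osculating space $O^j(y) \subseteq \Omega^N$ as the span of the vectors $y(\partial^{\alpha} w)$ with $|\alpha| \leq j$. It has dimension at most $\binom{j+d}{d}$.

If $x$ is generic and $\eta$ is an $F$-derivation of $\Omega$, then $\eta \circ x$ is an $\Omega$-linear combination of the $x \circ \partial_i$. So $\eta$ maps $O^j(x)$ into $O^{j+1}(x)$. On the other hand, derivations extend in characteristic zero, so for generic $y$ each $y \circ \partial_i$ has the form $\eta_i \circ y$. Applying products of the $\eta_i$, we obtain
\begin{equation}
\label{osc-eq}
y(w) \in O^j(x) \quad \Longrightarrow \quad O^i(y) \subseteq O^{i+j}(x) \ \text{ for all } i \geq 0.
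\end{equation}

Next let $C$ be a $W$-small curve, and let $y$ be generic on $C$ over a field of definition $F'$. Write $y(w) = \sum_{l=1}^s g_l e_l$, where $s \leq r$, the $e_l$ lie in $(F')^N$, and the $g_l \in F'(y) \cong F'(C)$ are linearly independent over $F'$. Then $w|_C$ takes its values in the span of the $e_l$. Choose a nonzero $F'$-derivation $\eta$ of $F'(y)$ and extend it to $\Omega$. The field of constants of $\eta$ in $F'(y)$ is $F'$, so the Wronskian of the $g_l$ is nonzero. Hence each $e_l$ lies in the span of the vectors $\eta^i y(w)$ with $i < s$. We conclude that
\begin{equation}
\label{wronsk-eq}
w|_C \text{ takes its values in } O^{r-1}(y), \text{ for every typical point } y \text{ of a } W\text{-small curve } C.
\end{equation}

Now fix a generic point $x$. Consider the generic subvarieties $Z$ such that $w|_Z$ takes its values in $O^{(r-1) \dim Z}(x)$. The point $x$ is one of them; choose one, $Z$, of maximal dimension $e$. The entries of $w$ remain linearly independent over $\Omega$ on $X_{\Omega}$, while $\dim O^{(r-1)d}(x) \leq \binom{rd}{d} < N$. Hence $Z \neq X_{\Omega}$. Let $F_1$ be a field of definition of $Z$ containing $x(K)$, and let $y$ be generic on $Z$ over $F_1$.

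We claim that $Z$ contains every $W$-small curve $C$ for which $y$ is typical. Let $z$ be generic on $C$ over a field of definition containing $F_1$, and let $Z'$ be the smallest closed subvariety defined over $F_1$ which contains $z$. Then $Z'$ is irreducible and contains $C$. So it contains $y$, and therefore $Z$. By \eqref{wronsk-eq} and \eqref{osc-eq},
\[
z(w) \in O^{r-1}(y) \subseteq O^{(r-1)(e+1)}(x).
\]
The last space is defined over $F_1$, so it contains all the values of $w|_{Z'}$. The maximality of $e$ forces $Z' = Z$, which proves the claim.

The tangent space of $X_{\Omega}$ at $y$ is $\Der_F(K) \otimes_{K,y} \Omega$. Let $\mc{T}_y$ be the subspace spanned by the tangent lines of the $W$-small curves for which $y$ is typical. It is stable under $\aut(\Omega/y(K))$, a group with fixed field $y(K)$. Hence $\mc{T}_y = \mc{T} \otimes_{K,y} \Omega$ for a $K$-subspace $\mc{T} \subseteq \Der_F(K)$. By transitivity, the same $\mc{T}$ describes the corresponding subspace at every generic point. The claim shows that $\mc{T}_y$ is tangent to $Z$.

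Let $I \subseteq K \otimes_F F_1$ be the ideal of functions vanishing on $Z$, or equivalently at $y$. It is nonzero and proper. Since $\mc{T}_y$ is tangent to $Z$, the ideal $I$ is stable under $\partial \otimes 1$ for all $\partial \in \mc{T}$. Choose $0 \neq g = \sum_{i=1}^m \phi_i \otimes b_i \in I$ with $m$ minimal, and scale so that $\phi_1 = 1$. Then $m \geq 2$, and each of the families $(\phi_i)$ and $(b_i)$ is linearly independent over $F$. For $\partial \in \mc{T}$, the element $(\partial \otimes 1)g \in I$ is shorter than $g$, so it is zero. Thus $\phi_2 \notin F$ is killed by $\mc{T}$. Its differential along any $W$-small curve vanishes at all typical points of that curve, and so $\phi_2 \in \Const(W)$.
\end{proof}

For $a \in K^*$, we write $\tau = a\sigma$ for the semilinear bijection $\phi \mapsto a\sigma(\phi)$ of $K$.

\begin{proposition}
\label{nosmall-prop}
Let $\sigma$ be primitive and $\tau = a\sigma$. Suppose that $s, \tau s, \dots, \tau^R s \in K$ are linearly independent over $F$, and let $W$ be their span. Then there are no $W$-small curves.
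\end{proposition}
\begin{proof}
Let $W_i$ be the span of $s, \dots, \tau^i s$, and let $E_i = \Const(W_i)$. Since $W_{i+1} = W_i + \tau W_i$, \eqref{const-eq} shows that $E_{i+1}$ contains both $E_i$ and $\sigma E_i$. By Proposition~\ref{const-prop}, the $d+1$ fields $E_{R-d} \subseteq \dots \subseteq E_R$ have transcendence degree between $1$ and $d$ over $F$. They are algebraically closed in $K$, so $E_i = E_{i+1}$ for some $i$ in this range. Then $\sigma E_i \subseteq E_i$, and equality holds because both fields are algebraically closed in $K$ and have the same transcendence degree. By primitivity $E_i = K$, and so $E_R = K$.
\end{proof}

\section{Growth of matrix products}
\label{matrix-sec}

In this section we treat the inductive step when $\sigma$ is linear on the generic fiber. We begin with a standard fact about Newton polygons of difference modules (compare \cite[Chapter 14]{Ke}), for which we give a direct proof.

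\begin{lemma}
\label{newton-lem}
Let $E$ be a field with a nonarchimedean absolute value and an isometric automorphism $\sigma$. Let $\tau$ be a $\sigma$-semilinear bijection of $E^N$. For each $0 \neq e \in E^N$ there is $\rho > 0$ with $\|\tau^n e\| \sim \rho^n$ in the maximum norm.
\end{lemma}
\begin{proof}
Put $e_i = \tau^i e$, and let $e_s = \sum_{i<s} c_i e_i$ be the first linear dependence. Let $\rho = \max_i |c_i|^{1/(s-i)} > 0$, and let $l$ be the least index at which the maximum is attained. On the span of the $e_i$ we may use the equivalent norm $\|\sum_{i<s} x_i e_i\| = \max_i |x_i|\rho^i$. With the convention $x_{-1} = 0$, we have
\[
(\tau x)_i = \sigma(x_{i-1}) + c_i \sigma(x_{s-1}).
\]
After weighting by $\rho^i$, both terms have size at most $\rho\|x\|$.

Call $x \neq 0$ \emph{good} if $|x_i|\rho^i < \|x\|$ for all $i < l$. Suppose $x$ is good. Then for $i < l$ both terms above have weighted size less than $\rho\|x\|$. If $|x_{s-1}|\rho^{s-1} = \|x\|$, then in coordinate $l$ the second term alone has weighted size $\rho\|x\|$. Otherwise $\|x\|$ is attained at some $j < s-1$, and in coordinate $j+1$ the first term alone has this size. In either case $\|\tau x\| = \rho\|x\|$ and $\tau x$ is good. Since $e_{s-1}$ is good, the lemma follows.
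\end{proof}

For a nonzero matrix $Q$ over $\mb{C}(B)$, we write $\deg Q$ and $v(Q)$ for the corresponding invariants of the $\mb{C}$-span of its entries.

\begin{lemma}
\label{cocycle-lem}
Assume Hypothesis~\ref{fiber-hyp} with $\dim B \geq 1$, and compute degrees on $(B,A)$. Let $P \in \GL_N(E)$ and $P_n = \sigma^{n-1}(P) \cdots \sigma(P) P$. Then there are $q \geq 1$ and $\lambda \geq 0$ with $\deg P_{qn} = \lambda n + O(1)$.
\end{lemma}
\begin{proof}
For $v \in \mc{P}(B)$ put $\ell_v(Q) = v(\det Q)/N - v(Q)$. This vanishes on $\GL_N(\mc{O}_v)$, and is unchanged when $Q$ is multiplied on either side by an element of that group. Principal divisors have degree zero, so
\[
\deg P_n = \sum_{v \in \mc{P}(B)} \ell_v(P_n) \deg [v].
\]
Now $\sigma$ permutes $\mc{P}(B)$ and preserves $\deg [v]$. Only the finitely many orbits containing a $v$ with $P \notin \GL_N(\mc{O}_v)$ contribute. Replacing $(\sigma, P)$ by some $(\sigma^q, P_q)$, we may assume that each of these is a fixed point or is infinite. It suffices to show that each contributes a constant multiple of $n$, up to a bounded error.

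Suppose that $v\sigma = v$. Then $v(\det P_n) = n\,v(\det P)$. The rows of $P_n$ are the images of the standard basis under $\tau^n$, where $\tau(x) = \sigma(x)P$. So $v(P_n)$ has the required form by Lemma~\ref{newton-lem}.

Suppose that the orbit of $v$ is infinite, and choose $b$ with $\sigma^i(P) \in \GL_N(\mc{O}_v)$ for $|i| > b$. The number
\[
\ell_{v\sigma^i}(P_n) = \ell_v\bigl(\sigma^{i+n-1}(P) \cdots \sigma^i(P)\bigr)
\]
depends only on $[i, i+n-1] \cap [-b,b]$, and is zero if this set is empty. For $n > 2b$, the intersection is all of $[-b,b]$ for exactly $n - 2b$ values of $i$, and is a nonempty proper subset for $4b$ values. Summing over $i$ completes the proof.
\end{proof}

\begin{proposition}
\label{linear-prop}
Assume Hypothesis~\ref{fiber-hyp}. If $\sigma$ is linear over $E$, then it is bounded over $\mb{C}$.
\end{proposition}
\begin{proof}
This is clear if $E = \mb{C}$, so assume $\dim B \geq 1$. Let $w \in K^N$ be a column vector whose entries form an $E$-basis of a system as in Definition~\ref{slow-def}(3). After scaling, its first entry is $1$. There is $P \in \GL_N(E)$ such that $\sigma(w)$ is a $K^*$-multiple of $Pw$, and then $\sigma^n(w)$ is a multiple of $P_n w$. Let $W$ be the $\mb{C}$-span of the entries of $w$, and let $U$ be a big system for $E/\mb{C}$. Then $UW$ is big for $K/\mb{C}$, and $\deg \sigma^n U$ is bounded. So Lemma~\ref{compare-lem}(2) gives
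\begin{equation}
\label{upper-eq}
\delta(n) \preccurlyeq 1 + \deg P_n .
\end{equation}

For the reverse inequality, let $K'$ be the fraction field of the tensor product over $E$ of $N+1$ copies of $K$; this product is a domain because $K/E$ is regular. Let $w^{(i)}$ and $u^{(i)}$, for $0 \leq i \leq N$, be the copies of $w$ and of $\sigma^n(w)$. The determinant of any $N$ of the $w^{(i)}$ is the antisymmetrization of $w_1 \otimes \dots \otimes w_N$, so it is nonzero. Thus the $w^{(i)}$ form a projective frame of $\mb{P}^{N-1}(K')$, and $P_n$ is the unique projective transformation carrying it to the frame $(u^{(i)})$. By Cramer's rule, $P_n$ is proportional to a matrix whose entries are polynomials, depending only on $N$, in the entries of the $w^{(i)}$ and $u^{(i)}$. Since $1 \in W$, these polynomials lie in a fixed power of the product of the copies of $W$ and $\sigma^n W$. Applying Lemma~\ref{compare-lem}(2) to $E \subseteq K'$ and to each copy of $K$, we get $\deg P_n \preccurlyeq \delta(n)$.

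Since every positive power of $\sigma$ is slow, \eqref{liminf-eq} forces $\lambda = 0$ in Lemma~\ref{cocycle-lem}. By \eqref{upper-eq}, $\sigma^q$ is bounded, and hence so is $\sigma$.
\end{proof}

\section{The lower bound}
\label{lower-sec}

We work again with Notation~\ref{standard-not}. Fix a nonzero rational $d$-form $\omega$ of $K/F$, and on each model $Y$ let $K_Y$ be its divisor. The \emph{adjoint} of a system $W$ is
\[
\Adj(W) = \{ \phi \in K \mid v(\phi\omega) \geq v(W) \text{ for all divisorial } v \}.
\]
Regular forms pull back to regular forms, so $\Adj(W) = \HB^0(Y, K_Y + D_Y(W))$ for any model $Y$ which resolves $W$. Write $\sigma(\omega) = J\omega$ with $J \in K^*$. Directly from the definition,
\begin{equation}
\label{adj-eq}
\Adj(a\sigma W) = aJ\,\sigma \Adj(W), \qquad \text{and} \qquad W \subseteq \HB^0(X,G) \ \Longrightarrow \ \Adj(W) \subseteq \HB^0(X, G + K_X)
\end{equation}
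for every $a \in K^*$ and every divisor $G$ on any model $X$.

\begin{lemma}
\label{adj-lem}
If there are no $W$-small curves, then $\Adj(W)$ is a big system.
\end{lemma}
\begin{proof}
Let $Y$ resolve $W$, put $M = D_Y(W)$, and let $x \in Y(\Omega)$ be a generic point with ideal sheaf $\mathfrak{m}$. A curve through $x$ contracted by the morphism which $W$ defines would be $W$-small. So this morphism is generically finite, and $M$ is nef and big.

Let $W' \subseteq W \otimes_F \Omega$ consist of the sections of $M$ vanishing to order at least $d+2$ at $x$. It has codimension at most $r$. Any curve through $x$ on which all elements of $W'$ vanish would therefore be $W$-small. Hence $W' \neq 0$, and $x$ is an isolated zero of its base ideal $\mathfrak{b} \subseteq \mathfrak{m}^{d+2}$. Put $c = (d+1)/(d+2)$. The ideal $\mc{J}(\mathfrak{b}^c)$ is trivial away from the zeros of $\mathfrak{b}$, and $\mc{J}(\mathfrak{b}^c) \subseteq \mc{J}(\mathfrak{m}^{d+1}) = \mathfrak{m}^2$. By Theorem~\ref{pos-thm}(1), the sections of $K_Y + M$ on $Y_{\Omega}$ generate the $1$-jets at $x$. They thus define a generically finite map. As they form the space $\Adj(W) \otimes_F \Omega$, the system $\Adj(W)$ is big.
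\end{proof}

The next result shows that each block of $R$ iterates pays for one addition of the canonical divisor.

\begin{proposition}
\label{iterate-prop}
Suppose that $\sigma$ is primitive and not linear. Let $\tau = a\sigma$, let $V$ be a big system, and let $G$ be a divisor on a model $X$ such that $\tau^j V \subseteq \HB^0(X,G)$ for $0 \leq j \leq n$. Then
\[
\HB^0(X, G + \lfloor n/R \rfloor K_X) \neq 0.
\]
\end{proposition}
\begin{proof}
We use induction on $n$, for all $a$, $V$ and $G$ at once. For $n < R$ there is nothing to prove, so let $n \geq R$.

Suppose that for every $s \in V$ the sequence $s, \tau s, \tau^2 s, \dots$ were linearly dependent over $F$. Then each such sequence would span a finite-dimensional space. So $\sum_{j \geq 0} \tau^j V$ would be a big system mapped into itself, hence onto itself, by $\tau$. This is impossible because $\sigma$ is not linear. Choose $s \in V$ with independent iterates, and let $W$ be the span of $s, \dots, \tau^R s$.

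By Proposition~\ref{nosmall-prop} and Lemma~\ref{adj-lem}, the system $V' = \Adj(W)$ is big. Put $\tau' = aJ\sigma$. For $0 \leq j \leq n - R$ we have $\tau^j W \subseteq \HB^0(X,G)$, so \eqref{adj-eq} gives
\[
(\tau')^j V' = \Adj(\tau^j W) \subseteq \HB^0(X, G + K_X).
\]
Now apply the induction hypothesis to $\tau'$, $V'$, $G + K_X$ and $n - R$.
\end{proof}

To use this, we must choose the twist $a$ so that the systems $\tau^j V$ have a common pole divisor of small degree. The results of \S\ref{slow-sec} make this possible.

\begin{proposition}
\label{rc-prop}
Suppose that $\sigma$ is slow and primitive over $F$, and that the models of $K/F$ are geometrically rationally connected. Then some positive power of $\sigma$ is linear over $F$.
\end{proposition}
\begin{proof}
Suppose that no positive power is linear. By Proposition~\ref{adapted-prop}, there is an adapted model $X$, with boundary $\mc{S}$. Put $\mc{D} = \mc{P}(X) \smallsetminus \mc{S}$. Replace $\sigma$ by a power, and take $L$, $V$ and $Z_n$ as in Lemma~\ref{class-lem}. Numerical and linear equivalence agree on $X$, by Theorem~\ref{curves-thm}(4) and the injectivity of $\operatorname{Pic} X \to \operatorname{Pic} X_{\overline{F}}$.

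We first show that the elements of $\mc{S}$ are linearly independent in $N^1(X)$. The relations among them form the group
\[
\Lambda = \{ u \in K^* \mid v(u) = 0 \text{ for all } v \in \mc{D} \}/F^* \subseteq \mb{Z}^{\mc{S}},
\]
on which $\sigma$ acts. The coefficients of the divisor of $\sigma^n u$ are bounded in absolute value by $\deg \sigma^n(F + Fu) \preccurlyeq \delta(n)$. By Lemma~\ref{order-lem}, some $\sigma^q$ acts trivially on $\Lambda$. If $u$ represented a nontrivial class, then $\sigma^q$ would preserve both $F + Fu$ and the algebraic closure of $F(u)$ in $K$. By primitivity the latter would be $K$, so $F + Fu$ would be big and $\sigma^q$ would be linear. Hence $\Lambda = 0$.

Since $D_X(\sigma V)$ is linearly equivalent to $L + Z_1$, there is $a \in K^*$ such that $\tau = a\sigma$ satisfies $v(\tau V) = v(V)$ for all $v \in \mc{D}$. As $\mc{D}$ is invariant and $v(\tau^{j+1}V) = v(a) + (v\sigma)(\tau^j V)$, induction gives $v(\tau^j V) = v(V)$ for all $v \in \mc{D}$ and $j \geq 0$. So $D_X(\tau^j V) - L$ is supported on $\mc{S}$. Its numerical class has norm $\preccurlyeq \delta(j)$, because $\tau^j V$ is a $K^*$-multiple of $\sigma^j V$. By the independence just proved, its coefficients are also $\preccurlyeq \delta(j)$. Writing $S$ for the sum of the elements of $\mc{S}$, we obtain a constant $C$ with
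\[
D_X(\tau^j V) \leq L + C\delta(j) S \qquad \text{for all } j \geq 0.
\]

Given $\epsilon > 0$, choose $m$ and $n$ with $\delta(j) \leq \epsilon n$ for $m \leq j \leq m+n$. Proposition~\ref{iterate-prop} applies to the big system $\tau^m V$ and the divisor $G = L + \lceil C\epsilon n \rceil S$. So $G + \lfloor n/R \rfloor K_X$ is linearly equivalent to an effective divisor. Intersecting with a fixed free rational curve $\gamma$ on $X_{\overline{F}}$, we find
\[
2 \lfloor n/R \rfloor \leq (L.\gamma) + \lceil C \epsilon n \rceil (S.\gamma).
\]
Since $n \geq 1/\epsilon$, this fails for small $\epsilon$.
\end{proof}

\section{Proof of the main theorem}
\label{final-sec}

It remains to assemble the three cases treated above.

\begin{theorem}
\label{final-thm}
Let $K/\mb{C}$ be a finitely generated extension of transcendence degree $d \geq 1$, and let $\sigma \in \aut_{\mb{C}}(K)$. If $\sigma$ is slow, then it is bounded. Equivalently, if $\delta$ is unbounded, then there is $\epsilon > 0$ such that
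\[
\max_{m \leq j \leq m+n} \delta(j) > \epsilon n \qquad \text{for all } m \geq 0 \text{ and } n \geq 1.
\]
\end{theorem}
\begin{proof}
Let $\sigma$ be slow. We use induction on $d$, and we may replace $\sigma$ by a positive power at any time. Consider the fields $\mb{C} \subseteq E \subsetneq K$ which are algebraically closed in $K$ and preserved by some positive power of $\sigma$. Choose one of maximal transcendence degree, and assume that $\sigma(E) = E$. Then $\sigma$ is primitive and slow over $E$. If $E \neq \mb{C}$, then $\sigma|_E$ is slow over $\mb{C}$, and so it is bounded by induction. A connected group of automorphisms acts trivially on numerical classes. Thus by Theorem~\ref{weil-thm} we may assume that Hypothesis~\ref{fiber-hyp} holds.

If the geometric generic fiber of $\pi: X \to B$ is not uniruled, we are done by Proposition~\ref{nonuniruled-prop}. Suppose that it is uniruled. By Theorem~\ref{curves-thm}(3), the function field of the base of its maximal rationally connected fibration is a proper subfield of $K \otimes_E \overline{E}$, and is preserved by every automorphism of $K \otimes_E \overline{E}$ which preserves $\overline{E}$. By Galois descent it comes from a field $E \subseteq E' \subsetneq K$, algebraically closed in $K$, and $\sigma(E') = E'$. Primitivity gives $E' = E$, so the geometric generic fiber is rationally connected. By Proposition~\ref{rc-prop}, applied to $K/E$, a power of $\sigma$ is linear over $E$. Then $\sigma$ is bounded by Proposition~\ref{linear-prop}.
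\end{proof}

Our last lemma shows that one large degree forces many others nearby.

\begin{lemma}
\label{spread-lem}
Let $K$ and $\sigma \in \aut_{\mb{C}}(K)$ be as in Theorem~\ref{final-thm}. For all $q \geq 1$ and $m \geq dq$, there is an integer $i$ with $0 < |i| \leq d$ and $\delta(m + iq) \geq \delta(m)/d^2$.
\end{lemma}
\begin{proof}
Write $\delta(j) = \deg \sigma^j V$, and let $L_j = D_Y(\sigma^j V)$ on a model $Y$ which dominates $X$ and resolves the finitely many systems that occur. The $L_j$ are nef and big. As $\sigma$ is an automorphism of $K$, their intersection numbers do not change when all indices are shifted by the same amount.

One of the $d+1$ summands of $M_0 = \sum_{i=0}^d L_{iq}$, say $L_{i_0 q}$, satisfies $(L_{i_0q}.M_0^{d-1}) \leq (M_0^d)/(d+1)$. Shifting, we get $(L_m.M^{d-1}) \leq (M^d)/(d+1)$ for $M = \sum_{i=0}^d L_{m + (i-i_0)q}$. By Theorem~\ref{pos-thm}(2), $tM - L_m$ is big for every rational $t > d/(d+1)$. Intersecting with $H^{d-1}$ and passing to the limit gives
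\[
\delta(m) \leq d \sum_{i \neq i_0} \delta\bigl(m + (i - i_0)q\bigr).
\]
The sum has $d$ terms, so one of them is at least $\delta(m)/d^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro-thm}]
The triple $(X,H,f)$ is defined over a countable algebraically closed field, which embeds in $\mb{C}$. Degrees are unchanged by field extension, so we may assume that $k = \mb{C}$.

Suppose that $f$ has topological degree $e \geq 2$. The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{La} gives $\deg f^j \geq e^{j/d} (H^d)$. So the larger half of any $n$ consecutive nonnegative integers has the required property.

Now let $f$ be birational, and let $\sigma = f^*$ on $K = \mb{C}(X)$. By Lemma~\ref{compare-lem}(1), applied on a resolution of $X$, we have $\deg f^j \sim \delta(j)$. Let $\epsilon$ be as in Theorem~\ref{final-thm}. Consider $I = \{m_0, \dots, m_0 + n - 1\}$ with $n$ large, and put $l = \lfloor n/3 \rfloor$. There is $m$ with $m_0 + l \leq m \leq m_0 + 2l - 1$ and $\delta(m) > \epsilon (l-1)$. For each $1 \leq q \leq l/d$, Lemma~\ref{spread-lem} gives $j = m + iq \in I$ with $\delta(j) > \epsilon(l-1)/d^2$. Each $j$ arises from at most $d$ values of $q$, so there are at least $\lfloor l/d \rfloor /d$ such integers $j$. This proves the theorem for all sufficiently large $n$, with $c$ independent of $m_0$. Since all degrees are at least $1$, the remaining values of $n$ are covered by decreasing $c$.
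\end{proof}

\end{document}
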